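# The sharp $L^p$ range for elliptic systems on Lipschitz domains, and failure of the maximum principle for Stokes and Lamé

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen proved that the $L^p$ Dirichlet problem for real symmetric constant-coefficient elliptic systems on Lipschitz domains in $\mathbb R^d$, $d\ge4$, is solvable for $2\le p\le 2(d-1)/(d-3)$. We show that this range is sharp in every dimension, already for second-order systems. The dual range for the Neumann and regularity problems is also sharp. We further show that the weak maximum principle fails in Lipschitz domains for the Stokes system when $d\ge36$, and for every Lamé system with $\mu>0$, $\lambda+\mu>0$ when $d$ is large.

## 1. Introduction

A *symmetric system* of order $2\ell$ is an operator
$$\mathcal L=(\nabla^\ell)^*A\nabla^\ell$$
on vector-valued functions, where $A$ is a constant, real, symmetric, positive definite matrix. Let $D\subset\mathbb R^d$ be a bounded Lipschitz domain with connected boundary, and let $N$ be the nontangential maximal function.

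The Dirichlet problem $(D)_p$ asks for a unique solution with $\|N(\nabla^{\ell-1}u)\|_{L^p(\partial D)}$ controlled by the $L^p$ norm of the data. For $\ell=1$, the regularity and Neumann problems $(R)_p$ and $(N)_p$ ask for control of $\|N(\nabla u)\|_p$ by $W^{1,p}$ Dirichlet data and by $L^p$ conormal data, respectively. The estimate in $(D)_\infty$ is the weak (Agmon–Miranda) maximum principle.

### Previous results

The $L^2$ theory is due to Dahlberg, Fabes, Kenig, Verchota and Gao [DKV, FKV, G], and in higher order to Pipher and Verchota [PV1, V]. For $d=3$, the Dirichlet problem is solvable for all $2\le p\le\infty$ [DK, PV2, S0].

For $d\ge4$, the best general results are those of Shen [S1, S2, S3] and Kilty–Shen [KS]. With $\varepsilon>0$ depending on $\mathcal L$ and $D$, they give
$$(D)_p\ \text{ for }\ 2-\varepsilon<p<\frac{2(d-1)}{d-3}+\varepsilon,$$
$$(R)_p\text{ and }(N)_p\ \text{ for }\ \frac{2(d-1)}{d+1}-\varepsilon<p<2+\varepsilon .$$
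Kilty [Ki] obtained the first range for the Stokes system.

The endpoint $2$ is sharp for the Laplacian. The endpoint $2(d-1)/(d-3)$ was known to be sharp when $\ell\ge2$ and $4\le d\le2\ell+1$; see [PV2, S2]. To my knowledge, its sharpness was open in all other cases, including every second-order case. The unbounded solutions of second-order equations in [MNP] require complex, non-self-adjoint coefficients.

For the Stokes system, and for Lamé systems with $\lambda+\mu>0$, Dindoš and Maz'ya [DM] proved $(D)_p$ for all $2\le p\le\infty$, in every dimension, on domains with an isolated conical point. The survey [MS, §2.2] regards this as a strong indication that the same holds on Lipschitz domains. The optimal range for Stokes is still listed as open in [MP].

### New results

**Theorem 1.** Let $d\ge4$.

(a) Let $\ell\ge1$, $d\ge2\ell+2$ and $p>\frac{2(d-1)}{d-3}$. There are a symmetric system of order $2\ell$, a bounded Lipschitz domain $D$, and $f\in C_c^\infty(\mathbb R^d)$ such that no solution with the Dirichlet data of $f$ satisfies $N(\nabla^{\ell-1}u)\in L^p(\partial D)$.

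(b) Let $1<p<\frac{2(d-1)}{d+1}$. Each of $(R)_p$ and $(N)_p$ fails for some second-order symmetric system on some bounded Lipschitz domain.

Together with the results above, this determines the ranges valid for all symmetric systems and all Lipschitz domains. For every $d\ge4$ and every order, $(D)_p$ with $p\ge2$ always holds **if and only if** $p\le\frac{2(d-1)}{d-3}$. In second order, $(R)_p$ and $(N)_p$ always hold **if and only if** $\frac{2(d-1)}{d+1}\le p\le2$. In particular, the weak maximum principle fails for second-order symmetric systems in every dimension $d\ge4$.

Next consider, for $\tau\ge0$, the system
$$-\Delta u+\nabla q=0,\qquad \operatorname{div}u+\tau q=0. \tag{1}$$
This is the Stokes system if $\tau=0$. It is the Lamé system $\mu\Delta u+(\lambda+\mu)\nabla\operatorname{div}u=0$ if $\tau=\mu/(\lambda+\mu)$. Put $\beta=1/(1+2\tau)$.

**Theorem 2.** Suppose that
$$(d-3)\,\beta\,\big(\sqrt{1+\beta}-1\big)^2>4\sqrt{1+\beta}. \tag{2}$$
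Then there are a bounded Lipschitz domain $D\subset\mathbb R^d$ and an unbounded solution $u\in H^1(D)$ of (1) whose boundary values are those of a function in $C_c^\infty(\mathbb R^d)$. Moreover, $(D)_p$ fails in $D$ for all sufficiently large finite $p$.

For each $\tau$, condition (2) holds when $d$ is large. For Stokes it reads $d-3>16+12\sqrt2$, that is, $d\ge36$. I do not determine the optimal $p$ for the Stokes system itself, or decide its maximum principle for $4\le d\le35$.

### Method

Barton and Mayboroda [BM] treat a higher-order operator as a composition of lower-order operators with a coefficient in the middle. This lets them carry second-order estimates up to fourth order. We use composition to carry singularities down.

Let $Q$ be the orthogonal projection of $m$-tensors onto the complement of the symmetric tensors. Then, for every $a\ge0$,
$$(-\Delta)^m=(\nabla^{m-\ell})^*\,\mathcal L_a\,\nabla^{m-\ell},\qquad \mathcal L_a=(\nabla^\ell)^*(I+aQ)\nabla^\ell. \tag{3}$$
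We show that, as $a\to\infty$, the middle factor inherits the singular exponent of $(-\Delta)^m$ outside a thin cone. For $m=\lfloor d/2\rfloor$, that exponent is as bad as the $L^2$ theory allows.

By [DM], a cone cannot prove Theorem 2. Instead we use layer potentials on a lacunary sequence of obstacles in $\mathbb R^{d-1}$, and then stretch these obstacles into a Lipschitz graph in $\mathbb R^d$. Lacunary amplification was recently used by Li [L] for polyharmonic equations in non-Lipschitz domains.

## 2. Tools

Functions are complex-valued, the dot product is bilinear, and $r=|x|$. We write $\mathrm{Sym}^n$ for the symmetric $n$-tensors on $\mathbb R^d$.

### 2.1. Homogeneous functions

Fix $0<\varrho<1$. Let $G$ be either $(0,\infty)$ or $\varrho^{\mathbb Z}$, and let $\mathbb M=(\mathbb R^d\setminus0)/G$, a compact manifold. A function has *degree* $z\in\mathbb C$ if $f(sx)=s^zf(x)$ for all $s\in G$.

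Put $H^n_z=r^zH^n(\mathbb M)$ and $L^2_z=H^0_z$. For a $G$-invariant open set $\Omega$, put $\mathcal D_z(\Omega)=r^zC_c^\infty(\Omega/G)$. Its closures in these spaces are denoted by $\mathring H^n_z(\Omega)$ and $L^2_z(\Omega)$.

When the degrees of $f$ and $g$ add up to $-d$, set
$$\langle f,g\rangle=\int_{\varrho<r<1}f\cdot g\,dx .$$
The boundary terms cancel when one integrates by parts in this pairing. Hence a homogeneous equation can be checked in $\Omega$ by testing against $\mathcal D_{z'}(\Omega)$, with $z'$ the complementary degree. We use three further elementary facts.

**(H1)** If $f\in H^n_z$ and $\operatorname{Re}z-n>-d$, then its derivatives of order at most $n$ are locally integrable and are its distributional derivatives on $\mathbb R^d$. This follows by cutting off near $0$.

**(H2)** On $H^1_{1-d/2}$, the quantity $\langle\nabla u,\nabla\bar u\rangle$ is equivalent to the squared norm. Indeed, for $u=r^{1-d/2}v$ it is the integral of $|r\nabla v|^2+(1-d/2)^2|v|^2$ against $r^{-d}dx$.

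**(H3)** Let $G=(0,\infty)$. Let $Y$ be a $\mathrm{Sym}^n$-valued field of degree $\zeta\notin\{-1,\dots,-n\}$ on an open cone. Suppose it is *curl-free*: $\partial_iY_{jI}=\partial_jY_{iI}$. Then
$$Y=\nabla^n\psi,\qquad \psi=\frac{x^{\otimes n}\cdot Y}{(\zeta+1)\cdots(\zeta+n)} .$$
To see this, iterate the identity $\partial_j\sum_ix_iY_{iI}=(\zeta+1)Y_{jI}$.

### 2.2. Persistence of eigenvalues

The first lemma is a standard operator version of Hurwitz's theorem.

**Lemma 3.** Let $T_j(z)$ and $T(z)$ be holomorphic families of bounded operators on a Hilbert space, for $z$ in a connected open set. Suppose that $T_j\to T$ in norm, locally uniformly. Suppose also that $T(z_*)$ is invertible for some $z_*$, and that $T(z)-T(z_*)$ is compact for every $z$. If $\ker T(z_0)\ne0$, then for large $j$ there are $z_j\to z_0$ with $\ker T_j(z_j)\ne0$.

*Proof.* By the analytic Fredholm theorem, $T$ is invertible on the boundary of every sufficiently small disc centred at $z_0$. For large $j$, the operators $T_j$ are Fredholm of index zero on the closed disc, with uniformly bounded inverses on its boundary.

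Suppose that infinitely many $T_j$ were injective throughout the disc. The maximum principle would then bound $T_j(z_0)^{-1}$ uniformly. This contradicts $T_j(z_0)v\to0$ for $0\ne v\in\ker T(z_0)$. ∎

We identify bounded sesquilinear forms with operators. Call $z$ an *eigenvalue* of a family of forms $b_z$ on a subspace $X$ if some $0\ne v\in X$ satisfies $b_z(v,w)=0$ for all $w\in X$.

Closed subspaces $X_j$ *converge* to $X$ (in Mosco's sense) if every element of $X$ is a strong limit of elements of $X_j$, and every weak subsequential limit of elements of $X_j$ lies in $X$.

**Lemma 4.** Let $b_z$ be forms on a Hilbert space $\mathcal H$, polynomial in $z$. Suppose that $\operatorname{Re}b_{z_*}$ is coercive and that every $b_z-b_{z_*}$ is compact. If $X_j\to X$, then each eigenvalue on $X$ is a limit of eigenvalues on $X_j$.

*Proof.* Let $S_j,S:\mathcal H^*\to\mathcal H$ be the Lax–Milgram solution operators of $b=b_{z_*}$ on $X_j$ and $X$. For fixed $f$, the sequence $v_j=S_jf$ is bounded, and each weak limit point equals $v=Sf$. Moreover,
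$$b(v_j-v,v_j-v)=f(v_j)-b(v_j,v)-b(v,v_j-v)\to0 .$$
So $S_j\to S$ strongly.

Let $K(z):\mathcal H\to\mathcal H^*$ represent $b_z-b$. By compactness, $I+S_jK(z)\to I+SK(z)$ in norm, locally uniformly. The kernels of these operators are the eigenspaces on $X_j$ and $X$. Apply Lemma 3. ∎

### 2.3. Multipliers that preserve supports

Let $R$ be a Fourier multiplier whose symbol is smooth off $0$ and homogeneous of degree zero. Let $-d<\operatorname{Re}z<0$. A smooth function $f$ of degree $z$ lies in $L^{p_1}+L^{p_2}$ for some $1<p_1<p_2<\infty$. Thus $Rf$ is defined and has degree $z$, and composition of multipliers corresponds to multiplication of symbols.

**Lemma 5.** In this strip, $R(z)=r^{-z}Rr^z$ is bounded on every $H^n(\mathbb M)$ and is holomorphic in $z$. The differences $R(z)-R(z_1)$ are compact on $L^2(\mathbb M)$.

*Proof.* Off the origin, the kernel $k$ of $R$ is smooth and homogeneous of degree $-d$. Take $\chi\in C_c^\infty(\mathbb R^d\setminus0)$ equal to $1$ near $\{\varrho\le r\le1\}$.

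On that annulus, $v\mapsto R((1-\chi)r^zv)$ is smoothing and holomorphic in $z$. Indeed, the contributions of the annuli near $0$ and $\infty$ form convergent geometric series. The map $v\mapsto r^{-z}R(\chi r^zv)$ is bounded and holomorphic by Plancherel's theorem. Its differences have kernels
$$k(x-y)\chi(y)\big[(|y|/|x|)^z-(|y|/|x|)^{z_1}\big]=O(|x-y|^{1-d}),$$
so they are compact. ∎

By density, $\widehat{Rf}=R(\xi)\hat f$ away from $\xi=0$ for all $f\in L^2_z$. A polynomial whose degree in the above sense has negative real part is zero. So identities between such functions and their derivatives can be checked on symbols at $\xi\ne0$.

We next use a cone-supported fundamental solution of the divergence, a classical device of Calderón and Bogovskiĭ type; compare [CMT]. Given $L>0$, let $\Sigma=\{x_d\ge2L|x'|\}$. Choose a real $\eta\in C^\infty(\mathbb S^{d-1})$, supported in $\Sigma$, with integral $1$. Put
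$$\kappa(x)=\eta(x/r)\,x/r^d,\qquad \theta=i\hat\kappa .$$
Then $\operatorname{div}\kappa=\delta_0$. The function $\theta$ is smooth off $0$, is homogeneous of degree $-1$, and satisfies $\xi\cdot\theta(\xi)=1$. Convolution with $\partial_i\kappa_j$ is a real operator $R_{ij}$ with symbol $\xi_i\theta_j$.

**Lemma 6.** Let $O=\{x_d>g(x')\}$, where $g$ has degree $1$ and is $L$-Lipschitz.

(a) Each $R_{ij}$ preserves $L^2_z(O)$ for $-d<\operatorname{Re}z<0$.

(b) The map $f\mapsto\kappa*f$ is a bounded right inverse $L^2_{-d/2}\to H^1_{1-d/2}$ of the divergence. It maps $L^2_{-d/2}(O)$ into $\mathring H^1_{1-d/2}(O)$.

*Proof.* For smooth $f$ of degree $-d/2$, the convolution $\kappa*f$ converges absolutely off $0$, and its derivatives are the $R_{ij}f$. Boundedness follows from Lemma 5 and (H2).

Let $h=x_d-g(x')$. For $y\in\Sigma$,
$$h(x+y)\ge h(x)+y_d/2\ge h(x)+c_L|y| .$$
So for $0<c\le c_L$, the closed set $\{h\ge cr\}$ is stable under addition of $\Sigma$. Both operators therefore preserve the property of being smooth with compact support in $O/G$. The assertions follow by density. ∎

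## 3. A singular polyharmonic function

In Sections 3 and 4, take $G=(0,\infty)$ and $m=\lfloor d/2\rfloor$, and put
$$\gamma_0=m-\frac{d-1}2,\qquad \Omega_L=\{x_d>-L|x'|\}.$$
The following phenomenon is known [KM, PV2]. We include a short proof.

**Proposition 7.** For every $\delta>0$ there are $L>0$, a number $\gamma$ with $|\gamma-\gamma_0|<\delta$, and $0\ne\phi\in\mathring H^m_\gamma(\Omega_L)$ such that
$$\langle\nabla^m\phi,\nabla^m\psi\rangle=0\qquad\text{for all }\psi\in\mathring H^m_{2m-d-\gamma}(\Omega_L). \tag{4}$$

*Proof.* On $\mathcal H=H_0^m(\mathbb S^{d-1}\setminus\{-e_d\})$, consider
$$b_z(v,w)=\langle\nabla^m(r^zv),\nabla^m(r^{2m-d-z}\bar w)\rangle,\qquad z_*=m-d/2 .$$
The differences $b_z-b_{z_*}$ are compact, and $\|v\|_{H^m}^2\lesssim b_{z_*}(v,v)+\|v\|^2_{H^{m-1}}$.

If $b_{z_*}(v,v)=0$, then $r^{z_*}v$ is a polynomial. For odd $d$ we have $z_*=-1/2$, so $v=0$. For even $d$, the function $v$ is constant. It vanishes at $-e_d$ because $H^m(\mathbb S^{2m-1})\subset C^0$. Hence $b_{z_*}$ is coercive in both cases.

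The spaces $H^m_0(\Omega_L\cap\mathbb S^{d-1})$ increase with $L$ and have dense union in $\mathcal H$. By Lemma 4, it suffices to show that $\gamma_0$ is an eigenvalue on $\mathcal H$.

If $d=2m+1$, then $\gamma_0=0$. Points have zero $H^m$-capacity in dimension $2m$, so $1\in\mathcal H$. This is an eigenfunction.

If $d=2m$, then $\gamma_0=1/2$. With $w=x_d+i|x'|$, put
$$\phi_0(x)=\int_0^\infty\log\frac{|x+se_d|}{s}\,\frac{ds}{\sqrt s}=2\pi\operatorname{Re}\sqrt w=\pi\sqrt{2(r+x_d)} .$$
Since $\log r$ is $m$-harmonic off $0$, the function $\phi_0$ is $m$-harmonic off the negative $x_d$-axis. Near $-e_d$ we have $|\nabla^j\phi_0|\lesssim|x'|^{1-j}$. Cutting it off at distance $\epsilon$ from $-e_d$ therefore changes it by $O(\epsilon^{1/2})$ in $H^m(\mathbb S^{2m-1})$. So its restriction to the sphere lies in $\mathcal H$ and is an eigenfunction. ∎

## 4. Passing to systems of lower order

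Fix $0<\delta<1/8$. Take $L,\gamma,\phi$ from Proposition 7, put $\Omega=\Omega_L$, and take $\kappa$ corresponding to $L$. One argument will treat both boundary conditions. Its data are:

- a real Euclidean space $E$, an isometric embedding $\iota:\mathrm{Sym}^m\to E$, and $Q=I-\iota\iota^*$;
- a projection $P$ on $E$-valued functions, whose entries are real polynomials in the $R_{ij}$, such that
$$\operatorname{ran}P(\xi)\cap\ker Q=\mathbb C\,\iota\xi^{\otimes m}\qquad(\xi\ne0). \tag{5}$$

For $-d<\operatorname{Re}\zeta<0$, put $\zeta'=-d-\zeta$ and
$$\mathcal Z_\zeta=\{X\in L^2_\zeta(\Omega;E):PX=X\}.$$

**Proposition 8.** For all large $a$ there are $\zeta$ with $|\zeta+\frac{d-1}2|<2\delta$ and $0\ne F\in\mathcal Z_\zeta$ such that
$$\langle(I+aQ)F,Y\rangle=0\qquad\text{for all }Y\in\mathcal Z_{\zeta'}. \tag{6}$$

*Proof.* **Step 1: removing the singular parameter.** Let $\Pi$ be the multiplier with symbol
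$$\Pi(\xi)X=\big(\theta^{\otimes m}\cdot\iota^*X\big)\,\iota\xi^{\otimes m}.$$
Its entries are real polynomials in the $R_{ij}$. We have $\Pi^2=\Pi$, $P\Pi=\Pi$ and $Q\Pi=0$. By Lemma 6, $\Pi$ preserves $\mathcal Z_\zeta$.

For $\epsilon\ge0$, set $J_\epsilon=\Pi+\epsilon(I-\Pi)$ and
$$B_\epsilon(X,Y)=\langle J_\epsilon X,J_\epsilon Y\rangle+\langle QX,QY\rangle,\qquad X\in\mathcal Z_\zeta,\ Y\in\mathcal Z_{\zeta'} .$$
If $\epsilon>0$, then $J_\epsilon$ is invertible on these spaces. Since $QJ_\epsilon=\epsilon Q$,
$$B_\epsilon(X,Y)=\langle(I+\epsilon^{-2}Q)J_\epsilon X,J_\epsilon Y\rangle. \tag{7}$$

**Step 2: a fixed Hilbert space.** Let $\zeta_*=-d/2$. The projections $P_\zeta=r^{-\zeta}Pr^\zeta$ on $L^2(\Omega/G;E)$ depend holomorphically on $\zeta$. Their derivative $\dot P_\zeta$ is compact by Lemma 5. In the strip, solve
$$\dot U=(\dot P_\zeta P_\zeta-P_\zeta\dot P_\zeta)U,\qquad U(\zeta_*)=I .$$
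This is Kato's transformation function [Ka, II.4.2 and VII.1.3]. It is holomorphic and invertible, and $P_\zeta U(\zeta)=U(\zeta)P_{\zeta_*}$. Integrating the equation shows that $U(\zeta)-I$ is compact.

The space $\mathcal H=\operatorname{ran}P_{\zeta_*}$ is closed under conjugation. On it define
$$b_{\epsilon,\zeta}(v,w)=B_\epsilon\big(r^\zeta U(\zeta)v,\ r^{\zeta'}U(\zeta')\bar w\big).$$
These forms are holomorphic in $\zeta$. They converge in norm to $b_{0,\zeta}$ as $\epsilon\to0$, locally uniformly. The differences $b_{0,\zeta}-b_{0,\zeta_*}$ are compact.

**Step 3: coercivity.** By (5), the symbol
$$X\mapsto\big(\Pi(\xi)X,\ QX,\ (I-P(\xi))X\big)$$
is injective. It therefore has a smooth left inverse, homogeneous of degree zero. Lemma 5 gives
$$\|X\|^2\lesssim\|\Pi X\|^2+\|QX\|^2\asymp B_0(X,\bar X),\qquad X\in\mathcal Z_{\zeta_*}.$$
Thus $b_{0,\zeta_*}$ is coercive.

**Step 4: an eigenvalue at $\epsilon=0$.** Put $\zeta_0=\gamma-m$ and $X_0=\iota\nabla^m\phi$. The function $\phi$ is nonzero and vanishes on an open set, so it is not a polynomial. Hence $X_0\ne0$. By (H1) and the symbols, $PX_0=\Pi X_0=X_0$ and $QX_0=0$.

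Let $Y\in\mathcal Z_{\zeta_0'}$. The field $\iota^*\Pi Y$ is curl-free in $\mathbb R^d\setminus0$ and vanishes outside $\Omega$. Also $\operatorname{Re}\zeta_0'+m<-\frac12+\delta<0$. By (H3), $\Pi Y=\iota\nabla^m\psi$, where $\psi\in H^m_{2m-d-\gamma}$ vanishes outside $\Omega$. Since $\Omega\cap\mathbb S^{d-1}$ is a smooth cap, $\psi\in\mathring H^m_{2m-d-\gamma}(\Omega)$. Now (4) gives
$$B_0(X_0,Y)=\langle\nabla^m\phi,\nabla^m\psi\rangle=0 .$$

By Lemma 3, for small $\epsilon>0$ there are $\zeta$ with $|\zeta-\zeta_0|<\delta$ and $0\ne X\in\mathcal Z_\zeta$ with $B_\epsilon(X,\cdot)=0$. By (7), $F=J_\epsilon X$ satisfies (6) with $a=\epsilon^{-2}$. ∎

### 4.1. The Dirichlet condition

Let $1\le\ell\le d/2-1$, so that $\ell<m$. Take $E=\mathrm{Sym}^\ell\otimes\mathrm{Sym}^{m-\ell}$, let $\iota$ be the inclusion, and put
$$P(\xi)X=\xi^{\otimes\ell}\otimes(\theta^{\otimes\ell}\cdot X),$$
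contracting the first $\ell$ indices. If $\xi^{\otimes\ell}\otimes W$ is fully symmetric, its contraction in any index with a vector orthogonal to $\xi$ vanishes. It is then a multiple of $\xi^{\otimes m}$. This proves (5).

Let $F$ be given by Proposition 8. It is curl-free in its first $\ell$ indices, and $\operatorname{Re}\zeta+\ell<0$. By (H3), $F=\nabla^\ell u$ with $0\ne u\in\mathring H^\ell_{\zeta+\ell}(\Omega)$. Take $Y=\nabla^\ell w$ in (6), with $w\in\mathcal D_{\zeta'+\ell}(\Omega)$. We obtain
$$\mathcal L_au=0\ \text{ in }\Omega,\qquad \nabla^{\ell-1}u\ne0\text{ has degree }z,\qquad \Big|z+\frac{d-3}2\Big|<2\delta, \tag{8}$$
where $z=\zeta+1$ and $\mathcal L_a$ is the middle factor in (3).

For $d=4,5$ and $\ell=1$, this operator is $-(1+\frac a2)\Delta+\frac a2\nabla\operatorname{div}$. It is a strongly elliptic Lamé operator with $\lambda+\mu<0$, a range not covered by [DM].

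### 4.2. The Neumann condition

Take $V=\mathbb R^d\otimes\mathbb R^d\otimes\mathrm{Sym}^{m-1}$ and $E=\mathbb R^d\otimes V$. Define
$$(\iota W)_{n,ijI}=\frac{\delta_{ni}W_{jI}-\delta_{nj}W_{iI}}{\sqrt{2(d-1)}},\qquad P(\xi)X=X-\theta\otimes(\xi\cdot X).$$
The map $\iota$ is isometric, and $P(\xi)$ projects onto $\{X:\xi\cdot X=0\}$. The condition $\xi\cdot\iota W=0$ says that $\xi_iW_{jI}=\xi_jW_{iI}$, that is, $W\in\mathbb C\xi^{\otimes m}$. This proves (5).

Here $\mathcal Z_\zeta$ consists of the fields in $L^2_\zeta(\Omega;E)$ that are divergence-free in all of $\mathbb R^d$. Test (6) with
$$Y=e_i\otimes\partial_jw-e_j\otimes\partial_iw,\qquad w\in\mathcal D_{\zeta'+1}(\Omega;V).$$
This shows that $(I+aQ)F$ is curl-free in $\Omega$. By (H3), it equals $\nabla u$ there, where $u\ne0$ has degree $z=\zeta+1$.

The matrix $A=(I+aQ)^{-1}$ is real, symmetric and positive definite. The identity $\operatorname{div}F=0$ becomes
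$$\int_\Omega A\nabla u\cdot\nabla w=0\quad\text{for all }w\in C_c^\infty(\mathbb R^d;V),\qquad \Big|z+\frac{d-3}2\Big|<2\delta. \tag{9}$$

## 5. The Stokes and Lamé systems

Assume (2), and put $k=d-1$ and $b=(k-2)\beta$. The velocity fundamental solution of (1) in $\mathbb R^k$ is
$$\hat\Gamma(\xi)=\frac1{|\xi|^2}\Big(I-\frac{\xi\otimes\xi}{(1+\tau)|\xi|^2}\Big),\qquad \Gamma(x)=\frac{c}{|x|^{k-2}}\Big(I+b\,\frac{x\otimes x}{|x|^2}\Big),$$
with $c>0$. The pressure kernel is a multiple of $x/|x|^k$. Let $H=\{x_1=0\}\subset\mathbb R^k$.

### 5.1. An obstacle that amplifies a uniform flow

**Lemma 9.** There are a closed $(k-1)$-dimensional ellipsoid $K\subset H\setminus0$, a probability measure $\nu_0$ on $K$ of finite Newtonian energy, and an orthogonal involution $\sigma$ preserving $H$, such that:

- $\Gamma*\nu_0$ equals a constant invertible matrix $M$ on the relative interior of $K$;
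- with $W=(\Gamma*\nu_0)(0)M^{-1}$, the matrix $\sigma(I-W)$ has an eigenvalue $\Lambda_0>1$.

*Proof.* We begin with Newton's chord argument. Let $\Phi$ be even, homogeneous of degree $2-k$, and integrable on $\mathbb S^{k-1}$. For $|x|<1$, let $r_\pm$ be the distances from $x$ to the sphere in the directions $\pm\omega$. Polar coordinates centred at $x$, followed by evenness, give
$$\int_{\mathbb S^{k-1}}\Phi(y-x)\,dy=\int_{\mathbb S^{k-1}}\Phi(\omega)\frac{2r_+}{r_++r_-}\,d\omega=\int_{\mathbb S^{k-1}}\Phi(\omega)\,d\omega. \tag{10}$$

Let $T=\operatorname{diag}(0,\epsilon,1,\dots,1)$ with $0<\epsilon<1/2$. Put $K=x_0+T\overline{B_1}$, and let $\nu_0$ be the image of normalized surface measure under $\omega\mapsto x_0+T\omega$. The function $|T\omega|^{2-k}$ is integrable on the sphere. Applying (10) to $|Ty|^{2-k}$ shows that $\nu_0$ has finite energy. Applying it to $\Gamma(Ty)$ shows that $\Gamma*\nu_0$ is a constant $M$ on the relative interior of $K$.

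By symmetry, $M$ is a positive multiple of
$$\operatorname{diag}\big(1,\ 1+bt_\epsilon,\ 1+\beta(1-t_\epsilon),\dots,1+\beta(1-t_\epsilon)\big),\qquad t_\epsilon=\frac{\int\epsilon^2\omega_2^2|T\omega|^{-k}\,d\omega}{\int|T\omega|^{2-k}\,d\omega}.$$
Write $\omega=(\sqrt{1-|y|^2}\cos\vartheta,\sqrt{1-|y|^2}\sin\vartheta,y)$, with $y$ in the unit ball of $\mathbb R^{k-2}$. Then $d\omega=d\vartheta\,dy$. As $\epsilon\to0$, the denominator of $t_\epsilon$ tends to infinity. With $h=\epsilon|\sin\vartheta|$, the numerator is at most
$$\int_0^{2\pi}\int_{\mathbb R^{k-2}}h^2\big(h^2+|y|^2/2\big)^{-k/2}\,dy\,d\vartheta,$$
which is finite and independent of $\epsilon$. Hence $t_\epsilon\to0$, and the diagonal matrix tends to $M_0=\operatorname{diag}(1,1,s^2,\dots,s^2)$, where $s=\sqrt{1+\beta}$.

Let $e=e_2+se_3$ and $\omega_0=(e_2-e_3)/\sqrt2$. By (2),
$$e\cdot(I+b\,\omega_0\otimes\omega_0)M_0^{-1}e=2-\frac{b(s-1)^2}{2s}<0 .$$
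Fix $\epsilon$ so small that $e\cdot\Gamma(\omega_0)M^{-1}e<0$. Take $x_0=R\omega_0$. As $R\to\infty$,
$$W=R^{2-k}\big(\Gamma(\omega_0)M^{-1}+o(1)\big).$$
Let $\sigma$ fix $e$ and equal $-I$ on $e^\perp$. Its eigenvalue $1$ is simple. So $\sigma(I-W)$ has a real eigenvalue
$$1-\frac{e\cdot We}{|e|^2}+O(|W|^2),$$
and this exceeds $1$ for large $R$. ∎

### 5.2. A self-similar solution in $\mathbb R^k$

For $0<\rho<1$, let $Z=\{0\}\cup\bigcup_{j\in\mathbb Z}\rho^j\sigma^jK$. This is a closed subset of $H$, invariant under $G=\rho^{2\mathbb Z}$.

**Proposition 10.** For small $\rho$, there is a solution $(u,q)$ of (1) in $\mathbb R^k\setminus Z$, of degrees $z_0$ and $z_0-1$, with $u\ne0$ and $-\frac12<\operatorname{Re}z_0<0$. Moreover, $q\in L^2_{\rm loc}(\mathbb R^k)$, and $\chi u\in H_0^1(\mathbb R^k\setminus Z)$ for all $\chi\in C_c^\infty(\mathbb R^k)$.

*Proof.* Let $\mathcal Y$ be the space of $\mathbb C^k$-valued $\nu\in H^{-1/2}(H)$ supported in $K$, with the equivalent squared norm $\int|\hat\nu(\eta)|^2|\eta|^{-1}d\eta$. Since $K$ is convex, smooth densities supported in its relative interior are dense in $\mathcal Y$.

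Let $w_\nu=\Gamma*\nu$ be the single layer potential and $q_\nu$ its pressure. Then $\nabla w_\nu,q_\nu\in L^2(\mathbb R^k)$. Write $(\cdot,\cdot)_H$ for the duality between traces on $H$ and densities. The form $(w_\nu,\overline{\nu'})_H$ is coercive on $\mathcal Y$, because
$$\int_{\mathbb R}\hat\Gamma(\xi_1,\eta)\,d\xi_1=\frac\pi{|\eta|}\Big(I-\frac{e_1\otimes e_1+\eta\otimes\eta/|\eta|^2}{2(1+\tau)}\Big)\ge\frac\pi{2|\eta|}I .$$

Fix a large $\Lambda_1>\Lambda_0$. For $1<|\Lambda|<\Lambda_1$, put
$$u(x)=\sum_{j\in\mathbb Z}\Lambda^j\sigma^jw_\nu(\rho^{-j}\sigma^jx),\qquad q(x)=\sum_{j\in\mathbb Z}\Lambda^j\rho^{-j}q_\nu(\rho^{-j}\sigma^jx).$$
Near $0$, the functions $w_\nu$, $\nabla w_\nu$ and $q_\nu$ are bounded by $C\|\nu\|$. Near infinity,
$$|w_\nu|+|x|\,|\nabla w_\nu|+|x|\,|q_\nu|\le C\|\nu\|\,|x|^{2-k}.$$
So, for small $\rho$, the series converge in $H^1_{\rm loc}\times L^2_{\rm loc}$ on $\mathbb R^k\setminus0$. They solve (1) off $Z$, and $u(\rho\sigma x)=\Lambda\sigma u(x)$.

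The same bounds show that, as $\rho\to0$,
$$u-w_\nu\longrightarrow\sum_{i\ge1}\Lambda^{-i}\sigma^iw_\nu(0)=(\Lambda-\sigma)^{-1}\sigma w_\nu(0)$$
in $C^1$ near $K$. The convergence is uniform for $\|\nu\|\le1$ and locally uniform in $\Lambda$. Thus the forms $(u,\overline{\nu'})_H$, which are holomorphic in $\Lambda$, converge in norm to
$$\big(w_\nu+(\Lambda-\sigma)^{-1}\sigma w_\nu(0),\ \overline{\nu'}\big)_H. \tag{11}$$
This is a finite-rank perturbation of a coercive form. It is itself coercive for large $|\Lambda|$, and we take $\Lambda_1$ large enough to include such a value.

Let $\sigma(I-W)v=\Lambda_0v$ with $v\ne0$, and take $\nu=-\nu_0M^{-1}v$. Then $w_\nu=-v$ on $K$ and $w_\nu(0)=-Wv$. Since $(\Lambda_0-\sigma)v=-\sigma Wv$, this $\nu$ lies in the kernel of (11) at $\Lambda_0$.

By Lemma 3, for small $\rho$ there are $\Lambda$ near $\Lambda_0$ and $\nu\ne0$ such that $u$ has zero trace on $K$. It then has zero trace on every $\rho^j\sigma^jK$. Also $u\ne0$. Otherwise $\nabla q=\nu$ near $K$; since $K$ is a null set with connected complement, $q$ would be constant there, and $\nu$ would vanish.

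The degree of $u$ is $z_0=\log\Lambda/\log\rho$. Its real part lies in $(-\frac12,0)$ for small $\rho$. In particular, $\nabla u$, $u/|x|$ and $q$ are locally square integrable on $\mathbb R^k$.

It remains to approximate $\chi u$ in $H^1$ by functions vanishing near $Z$. First cut off near $0$, which leaves finitely many ellipsoids. Near each of them, dilate the function slightly about the ellipsoid's centre, so that its trace vanishes on a neighbourhood of the ellipsoid in $H$. Then use the usual approximation of zero-trace functions on the two sides of $H$. ∎

### 5.3. Stretching the obstacles into a Lipschitz graph

**Proposition 11.** There is a Lipschitz function $\varphi$ on $\mathbb R^{d-1}$, of degree $1$ for $G=\rho^{2\mathbb Z}$ and smooth off $0$, with the following property. In $\Omega=\{x_d>\varphi(x')\}$, system (1) has a solution with
$$0\ne u\in\mathring H^1_z(\Omega),\qquad q\in L^2_{z-1}(\Omega),\qquad -\tfrac12<\operatorname{Re}z<0 .$$

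*Proof.* **Step 1: a stability criterion.** Let $\mathcal H=H^1(\mathbb M)^d\times L^2(\mathbb M)$. For $(v,s),(\tilde v,\tilde s)\in\mathcal H$, put
$$(u,q)=(r^zv,\ r^{z-1}s),\qquad (w,h)=\big(r^{2-d-z}\,\overline{\tilde v},\ r^{1-d-z}\,\overline{\tilde s}\big),$$
and define
$$b_z=\langle\nabla u,\nabla w\rangle-\langle q,\operatorname{div}w\rangle+\langle\operatorname{div}u+\tau q,h\rangle .$$
Its eigenvectors on $X(\Omega)=H_0^1(\Omega/G)^d\times L^2(\Omega/G)$ are the homogeneous solutions of (1) in $\Omega$ with zero Dirichlet data. Let $z_*=1-d/2$. Every term of $b_z-b_{z_*}$ contains an undifferentiated $v$ or $\tilde v$, so this difference is compact.

Suppose that $X(\Omega_j)\to X(\Omega_\infty)$. Suppose also that one bounded right inverse $\mathcal B:L^2_{-d/2}\to H^1_{z_*}$ of the divergence maps $L^2_{-d/2}(\Omega_j)$ into $\mathring H^1_{z_*}(\Omega_j)$ for every $j\le\infty$. We claim that every eigenvalue for $\Omega_\infty$ is then a limit of eigenvalues for $\Omega_j$.

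Identify $\mathcal H$ with $H^1_{z_*}\times L^2_{-d/2}$, and let $\Theta(u,q)=(u-\epsilon\mathcal Bq,q)$. This maps each $X(\Omega_j)$ onto itself, and
$$\operatorname{Re}b_{z_*}\big((u,q),\Theta(u,q)\big)\ge\|\nabla u\|^2+\epsilon\|q\|^2-C\epsilon\|\nabla u\|\,\|q\| .$$
By (H2), this is coercive for a small fixed $\epsilon>0$. Lemma 4, applied to $b_z(\cdot,\Theta\,\cdot)$, proves the claim.

**Step 2: Lipschitz domains.** Write $x=(x_1,y,t)\in\mathbb R\times\mathbb R^{d-2}\times\mathbb R$, and identify $H$ with the $y$-space. Let $\Omega_\infty=\mathbb R^d\setminus(Z\times\mathbb R)$. Extend the solution of Proposition 10 independently of $t$, with last velocity component zero. This shows that $z_0$ is an eigenvalue on $X(\Omega_\infty)$.

For $j\ge1$, define
$$g_j(y,t)=\frac{|y|}j-\frac t{j^2}-\operatorname{dist}(y,Z),\qquad \Omega_j=\{|x_1|>g_j(y,t)\}.$$
Equivalently,
$$\Omega_j=\big\{t>j|y|-j^2\big(|x_1|+\operatorname{dist}(y,Z)\big)\big\}.$$
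So $\Omega_j$ is a $G$-invariant Lipschitz graph domain.

Every compact subset of $\Omega_\infty/G$ eventually lies in $\Omega_j/G$. This gives the strong approximation required for $X(\Omega_j)\to X(\Omega_\infty)$.

For weak limits, the pressure component is unconstrained, because $Z\times\mathbb R$ is a null set. For the velocity, note that
$$\Omega_j\cap(Z\times\mathbb R)\subset\{x_1=0,\ t>j|y|\}.$$
Let $\chi\in C^\infty(\mathbb M)$ vanish near the $t$-axis. If $v_j\in H_0^1(\Omega_j/G)$, then $\chi v_j\in H_0^1(\Omega_\infty/G)$ for large $j$. The same therefore holds for $\chi v$, where $v$ is any weak limit. The axis has codimension $d-1\ge3$, so Hardy's inequality provides such cutoffs with $\chi v\to v$ in $H^1$. Hence $X(\Omega_j)\to X(\Omega_\infty)$.

The two halves of $\Omega_j$ are
$$\Omega_j\cap\{\pm x_1>0\}=\{\pm x_1>\max(g_j,0)\}.$$
They are graph domains in the directions $\pm e_1$, with Lipschitz constant at most $3$, uniformly in $j$. For $j=\infty$ they are half-spaces. Let $\kappa^\pm$ be the corresponding kernels from Lemma 6. Then
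$$\mathcal Bq=\kappa^+*(q\mathbf 1_{x_1>0})+\kappa^-*(q\mathbf 1_{x_1<0})$$
satisfies the hypothesis of Step 1. So some $\Omega_j$ has an eigenvalue with real part in $(-\frac12,0)$.

**Step 3: smoothing.** Fix this domain and write it as $\{t>\varphi_0(x')\}$, with $\varphi_0$ being $L$-Lipschitz. Let $\eta_0\ge0$ be a mollifier supported in the unit ball. For $0<\epsilon<1$, put
$$\varphi_\epsilon(x')=\int\varphi_0(x'+\epsilon|x'|\xi)\,\eta_0(\xi)\,d\xi+L\epsilon|x'| .$$
These functions have degree $1$, are smooth off $0$, and are $3L$-Lipschitz. They satisfy $\varphi_0\le\varphi_\epsilon\le\varphi_0+2L\epsilon|x'|$. So the corresponding spaces $X$ converge as $\epsilon\to0$, and Lemma 6 supplies a common $\mathcal B$.

By Step 1, $\varphi=\varphi_\epsilon$ gives an eigenvalue with real part in $(-\frac12,0)$ for small $\epsilon$. The velocity of an eigenvector cannot vanish, since its pressure would then be a constant of degree $z-1$, hence zero. ∎

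## 6. Proofs of the theorems

In each of (8), (9) and Proposition 11, $\Omega=\{x_d>\varphi(x')\}$ is a Lipschitz graph domain that is smooth off $0$. By classical boundary regularity, $u\in C^\infty(\overline\Omega\setminus0)$. In each case $1-d/2<\operatorname{Re}z<0$. Let
$$D=\{|x'|<1,\ \varphi(x')<x_d<C\},\qquad C>\max_{|x'|\le1}\varphi .$$
This is a bounded Lipschitz domain with connected boundary, and $u\in H^\ell(D)$. Here $\ell=1$ for (9) and Proposition 11.

**Theorems 1(a) and 2.** Take $u$ from (8) or from Proposition 11. Its Dirichlet data vanish near $0$, and it is smooth on $\overline\Omega\setminus0$. So its data on $\partial D$ are those of some $f\in C_c^\infty(\mathbb R^d)$.

We have $|\nabla^{\ell-1}u(x)|\le C|x|^{\operatorname{Re}z}$. The reverse bound holds along the $G$-orbit of any interior point where $\nabla^{\ell-1}u\ne0$, and this orbit approaches $0$ nontangentially. Membership of $N$ in $L^p$ is independent of the aperture. For a large aperture we obtain
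$$N(\nabla^{\ell-1}u)(x)\asymp|x|^{\operatorname{Re}z}\qquad(x\in\partial D\text{ near }0),$$
and the maximal function is bounded away from $0$. Thus it belongs to $L^2(\partial D)$, but not to $L^p(\partial D)$ when $p\,|\operatorname{Re}z|\ge d-1$.

Solutions with $N(\nabla^{\ell-1}u)\in L^2$ are uniquely determined by their Dirichlet data [DKV, FKV, G, V]. Hence no solution with these data has its maximal function in $L^p$. Since the systems are real, either $\operatorname{Re}u$ or $\operatorname{Im}u$ is a real counterexample.

This proves Theorem 2. For Theorem 1(a), choose $\delta$ so small that $p\big(\frac{d-3}2-2\delta\big)\ge d-1$.

**Theorem 1(b).** The hypothesis says that $p'>2(d-1)/(d-3)$. For second-order symmetric systems, unique solvability of $(R)_p$ is equivalent to that of $(D)_{p'}$ [KS, Theorem 1.3]. So the claim about $(R)_p$ follows from (a).

For $(N)_p$, take $u$ from (9), with $\delta$ so small that $p'|\operatorname{Re}z|\ge d-1$. The trace of $u$ on $\partial\Omega$ is nonzero. Otherwise, by (9), its extension by zero would solve the system in $\mathbb R^d\setminus0$, and would vanish by analyticity. By homogeneity, $u\notin L^{p'}(\partial D)$.

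The conormal derivative $g$ of $u$ on $\partial D$ vanishes near $0$, is bounded, and has mean zero. Suppose that $(N)_p$ holds. Let $h\in L^2(\partial D)$ have mean zero, and let $v$ be the variational Neumann solution with data $h$. By the $L^2$ theory, $N(\nabla v)\in L^2\subset L^p$, so the $(N)_p$ estimate applies to $v$. Symmetry of $A$ and the Poincaré inequality on $\partial D$ give
$$\Big|\int_{\partial D}u\cdot h\Big|=\Big|\int_{\partial D}g\cdot v\Big|\le C\|\nabla_{\tan}v\|_{L^p(\partial D)}\le C\|h\|_{L^p(\partial D)} .$$
By duality $u\in L^{p'}(\partial D)$, a contradiction. ∎
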